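\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{a4}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{question}[subsection]{Question}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\mC}{\mathbb C}
\newcommand{\mE}{\mathbb E}
\newcommand{\mF}{\mathbb F}
\newcommand{\mN}{\mathbb N}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\ff}{\mathfrak f}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
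\newcommand{\sm}{\setminus}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title{A linear bound in approximate cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a finite field $k$, or $k=\mC$, and a countable abelian group $G$. Suppose that $A$ maps $G$ to forms of degree $d$ over $k$, and that $A(g+g')-A(g)-A(g')$ always has Schmidt rank at most $r$. We show that $A$ is within rank $c(d)r$ of a homomorphism, provided that the characteristic is zero or larger than $d$. The constant depends on neither $k$ nor $G$. For multilinear forms no condition on the characteristic is needed. This answers both parts of a question of Kazhdan and Ziegler.

We deduce the result from a statement about cocycles of bounded partition rank on Eilenberg--MacLane spaces in the stable range.
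\end{abstract}

\maketitle

\section{Introduction}

Fix a field $k$, an abelian group $G$ and an integer $d\geq 2$. Let $M^d$ be the space of homogeneous polynomials of degree $d$ over $k$ in countably many variables. Split the variables into $d$ infinite groups, and let $N^d\subset M^d$ be the space of multilinear forms, that is, of polynomials which are linear in each group. We study maps from $G$ to these spaces which are additive up to an error of small rank.

\begin{definition}[Rank]
The {\em rank} $\rk(P)$ of $P\in M^d$ is the least $r$ such that $P=\sum_{i=1}^rQ_iR_i$ with $Q_i,R_i$ homogeneous polynomials of positive degree over $\bar k$. This is the $h$-invariant of \cite{schmidt}.
\end{definition}

\begin{definition}[Approximate homomorphisms]
A map $A:G\to M^d$ is an {\em $r$-homomorphism} if $\rk(A(g+g')-A(g)-A(g'))\leq r$ for all $g,g'\in G$.
\end{definition}

Kazhdan and Ziegler \cite{KZ} considered the case when $k=\mF_p$, $p>d+1$ and $G$ is a $k$-vector space of countable dimension. They proved that an $r$-homomorphism differs from a homomorphism by a map of rank at most some $R(r,k,d)$. They asked $a)$ whether $R$ can be taken independent of $k$, and even of the form $c(d)r$, and $b)$ whether the condition on $p$ can be dropped for maps to $N^d$. Our main result answers both questions positively.

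\begin{theorem}\label{Main}
For every $d\geq 2$ there is a constant $c(d)$ with the following property. Let $k$ be a finite field or $\mC$, and let $G$ be a countable abelian group. Let $M=N^d$, or let $M=M^d$ and $\operatorname{char}(k)=0$ or $\operatorname{char}(k)>d$. Then for any $r$-homomorphism $A:G\to M$ there is a homomorphism $\chi:G\to M$ such that
\[
\rk(A(g)-\chi(g))\leq c(d)\,r,\qquad g\in G.
\]
Moreover, a homomorphism $G\to M$ whose values have rank $\leq r$ takes values in an ideal generated by at most $c(d)r$ forms of degrees in $\{1,\ldots,d-1\}$.
\end{theorem}

\begin{remark}
The dependence on $r$ is optimal: take $A(0)$ of rank $r$ and $A(g)=0$ for $g\neq 0$. Some condition on the characteristic is necessary for $M^d$, by an example of Tao for $p=d=2$ quoted in \cite{KZ}.
\end{remark}

\begin{question}
$a)$ How fast must $c(d)$ grow? Our proof gives no reasonable estimate.

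$b)$ For which primes $p\leq d$ is there a linear bound for $M^d$ in characteristic $p$? We prove nothing in this range.
\end{question}

\begin{remark}
The argument of \cite{KZ} rests on the inverse theorem for the Gowers norms. Quantitative versions of that theorem are due to Gowers and Mili\'cevi\'c \cite{GM} and, with quasipolynomial bounds, to Mili\'cevi\'c \cite{Mi}. In that argument quasipolynomial bounds correspond to a bound for $R$ which is polynomial in $r$ and depends on $p$. The case of maps from $\mZ$ to complex matrices, also raised in \cite{KZ}, was treated for diagonal matrices in \cite{DESTV}, and for symmetric matrices and $r=1$ in \cite{STV}.
\end{remark}

In the language of \cite{KZ}, the approximate cohomology group $H^1_\cF(G,M)$ for the trivial action and the rank filtration is the group of maps which are $r$-homomorphisms for some $r$, modulo maps of bounded rank. Theorem \ref{Main} computes it.

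\begin{corollary}
For $k,G,M$ as in Theorem \ref{Main}, the map $\Hom(G,M)\to H^1_\cF(G,M)$ is onto. Its kernel consists of the homomorphisms with values in an ideal generated by finitely many forms of degrees in $\{1,\ldots,d-1\}$.
\end{corollary}

\begin{remark}
We do not use Gowers norms. We view $A$ as a cochain on a highly connected space $K(G,m)$ and halve the rank of its coboundary, modulo an ideal which does not depend on the simplex. Removing this ideal is the same problem for tensors of lower order, one cohomological degree higher. We therefore treat a range of degrees at once.

Several ideas are borrowed. Regularization of families of forms goes back to \cite{schmidt,GT,AH}. Random cones are a standard tool for coboundary expansion \cite{Gr}. Proposition \ref{matrix} is an analogue for the rank metric of the vanishing of products in stable cohomology, as in Pirashvili's lemma \cite{Pi}. Halving a rank over a field extension of bounded degree, and the estimate for pencils in Lemma \ref{slice}, are used in \cite{MZ2,CY}, where results close to Corollary \ref{cor}(a) also appear.
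\end{remark}

\section{Proof of Theorem \ref{Main}}

We call a field {\em compact} if a countable system of polynomial equations over it has a solution whenever each finite subsystem does. Finite fields, $\mC$, and nonprincipal ultrapowers over $\mN$ of any field are compact. From now on $k$ is compact and $G$ is a countable abelian group.

We write $a\ll b$ if $a\leq Cb$ with $C$ depending only on $d$ and on an integer $m$ introduced below. We write $a\ll_\Lambda b$ if $C$ may also depend on a parameter $\Lambda\in\mN$. The distinction is essential: errors will be $\ll e$, where $e>0$ is real, while most other quantities will only be $\ll_\Lambda e$. We say that $k$ is {\em large} if $|k|$ exceeds a bound depending only on $d,m,\Lambda$.

Let $I$ be a set of $d$ indices, let $X_i$, $i\in I$, be finite dimensional $k$-vector spaces, and put $X_B=\bigotimes_{i\in B}X_i$. The {\em partition rank} $\|F\|$ of $F\in X_I$ is the least number of products $F'\otimes F''$, with $F'\in X_B$, $F''\in X_{I\sm B}$ and $\emptyset\neq B\subsetneq I$, whose sum is $F$ \cite{Na}. For a function with values in $X_I$, the symbol $\|\cdot\|$ denotes the maximum over its values.

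\begin{definition}[Systems]
A {\em system} $\cU$ is a collection of linear maps $U_B\to X_B$, $\emptyset\neq B\subsetneq I$. Its {\em size} is $|\cU|=\sum\dim U_B$, and its {\em types} are the $B$ with $U_B\neq0$. We write $\cU+\cV$ for the direct sum of systems, and $\cU|_T$ for the part of $\cU$ with types contained in $T$.

Let $\la\cU\ra_T$ be the image of $\bigoplus_{B\subset T}U_B\otimes X_{T\sm B}$ in $X_T$, and let $\la\cU\ra^-_T$ be the image of the summands with $B\neq T$. Put $\la\cU\ra=\la\cU\ra_I$ and $\|F\|_\cU=\min_{F'\in\la\cU\ra}\|F-F'\|$.

A system $\cU$ is {\em $(N,e)$-regular} if, for every $B$ and every system $\cE$ with $|\cE|\leq N$, the preimage of $\la\cE\ra^-_B$ in $U_B$ has dimension at most $e$.
\end{definition}

Elements of $\la\cU\ra$ have partition rank at most $|\cU|$. A system of size $\leq\Lambda e$ is {\em sufficiently regular} if it is $(\Lambda^*e,e)$-regular with $\Lambda^*$ large enough in terms of $d$ and $\Lambda$.

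If $T=I\sm S$, we regard $U_S\otimes X_T$ as a space of tensors of order $|T|+1$, with $U_S$ as one factor. Then $\cU|_T$ is a system for this space. We denote by $\bar F$ the image in $X_I$ of $F\in U_S\otimes X_T$. Clearly $\|\bar F\|\leq\|F\|$, and $F\in U_S\otimes\la\cE\ra_T$ for some $\cE$ with $|\cE|\leq\|F\|$.

Fix an odd $m\geq3$. For a finite set $P$, let $K(P)$ be the group of $G$-valued simplicial $m$-cocycles on the full simplex with vertex set $P$. These can be pulled back along any map of finite sets. Put $[q]=\{0,\ldots,q\}$ and $K_q=K([q])$. The elements of $K_q$ are the $q$-simplices of the standard model of $K(G,m)$, and faces are given by restriction. Let $C^q(M)$ be the group of all maps $K_q\to M$, with the usual differential $\delta$.

We have $K_q=0$ for $q<m$ and $K_m=G$. The facets of an $(m+1)$-simplex are arbitrary $g_0,\ldots,g_{m+1}\in G$ with $\sum(-1)^ig_i=0$. Since $m$ is odd, the cocycles in $C^m(M)$ are the homomorphisms $G\to M$, and $\delta C^{m-1}(M)=0$.

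\begin{proposition}\label{main-finite}
Let $m\leq n\leq 2m+1-d$. For any cocycle $\kappa\in C^n(X_I)$ there are $\beta\in C^{n-1}(X_I)$ and a system $\cJ$ such that $\|\beta\|+|\cJ|\ll\|\kappa\|$ and $\kappa-\delta\beta$ takes values in $\la\cJ\ra$.
\end{proposition}

\begin{corollary}\label{cor}
The following hold with constants depending only on $d$.

{\rm (a)} A homomorphism $\eta:G\to X_I$ takes values in some $\la\cJ\ra$ with $|\cJ|\ll\|\eta\|$. The same is true for a linear map $\eta:H\to X_I$ with $\dim H<\infty$. In particular, the corresponding tensor in $H^*\otimes X_I$ has partition rank $\ll\max_\xi\|\eta(\xi)\|$.

{\rm (b)} If $A:G\to X_I$ satisfies $\|A(g+g')-A(g)-A(g')\|\leq r$ for all $g,g'$, then $\|A-\chi\|\ll r$ for some homomorphism $\chi$.
\end{corollary}

\begin{proof}
Take the least odd $m\geq d$. Part (a) is the case $n=m$; for a linear map, use the group generated by a basis of $H$. In (b), regard $A$ as an element of $C^m(X_I)$. Then $\|\delta A\|\ll r$, because the even and the odd facets of an $(m+1)$-simplex have the same sum. Apply Proposition \ref{main-finite} to $\delta A$, and let $\pi$ be a linear projection of $X_I$ onto $\la\cJ\ra$. Then $\chi=(1-\pi)(A-\beta)$ is a cocycle, and $\|A-\chi\|\leq\|\beta\|+|\cJ|$.
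\end{proof}

By passing to an ultrapower one sees that for finite $G$ part (b) holds over every field.

We prove Proposition \ref{main-finite} by induction on $d$. {\em Thus we assume it, and hence Corollary \ref{cor}, for tensors of order less than $d$.} We need two propositions, which are proved in Sections \ref{sec-matrix} and \ref{sec-division}. The first concerns matrices only. The {\em length} of an integral chain is the sum of the absolute values of its coefficients.

\begin{proposition}\label{matrix}
Let $m\leq n\leq 2m-1$, let $X,X'$ be finite dimensional, and let $a\in C^n(X\otimes X')$ have values of matrix rank $\leq\Lambda e$. Suppose that subspaces $Y(\tau)\subset X$ and $Z(\tau)\subset X'$ satisfy
\[
\delta a(\tau)\in Y(\tau)\otimes X'+X\otimes Z(\tau),\qquad\tau\in K_{n+1}.
\]
Let $\cS\subset K_n$ be finite. Then there are
\begin{itemize}
\item a cochain $\beta\in C^{n-1}(X\otimes X')$ of matrix rank $\ll_\Lambda e$,
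\item subspaces $U_0\subset X$ and $W_0\subset X'$ of dimension $\ll_\Lambda e$,
\item a homomorphism $h:\mZ K_{n-1}\to\mZ K_n$ taking simplices to chains of length $\ll1$,
\end{itemize}
with the following property. For each $\sigma\in\cS$ there is a chain $\sigma'\in\mZ K_n$ of length $\ll1$ such that $\sigma'-\sigma-h(\partial\sigma)$ is a boundary and
\[
a(\sigma')-\delta\beta(\sigma)\in(U_0+Y_\sigma)\otimes X'+X\otimes(W_0+Z_\sigma+E_\sigma).
\]
Here $Y_\sigma$ is a sum of $\ll_\Lambda1$ spaces $Y(\tau)$, $Z_\sigma$ is a sum of $\ll1$ spaces $Z(\tau)$, and $\dim E_\sigma\ll e$.
\end{proposition}

The second says that a regular system has, up to a small error, only the trivial syzygies.

\begin{proposition}\label{division}
Let $k$ be large and let $\cU$ be a sufficiently regular system of size $\leq\Lambda e$. If $F_B\in U_B\otimes X_{I\sm B}$ and $\|\sum_B\bar F_B\|\leq e$, then $\|F_S\|_{\cU|_{I\sm S}}\ll e$ for every $S$.
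\end{proposition}

Regular systems are produced by the following lemma.

\begin{lemma}\label{regular}
For each increasing $f:\mN\to\mN$ and each $\Lambda$ there is $\Lambda'$ with the following property. Let $|\cJ|+|\cV|\leq\Lambda e$, and let $\cJ$ be $(f(\Lambda')e,e)$-regular, for example $\cJ=0$. Then there are $\Lambda_1\leq\Lambda'$ and $\cV'$ such that $\cJ+\cV'$ has size $\leq\Lambda_1e$ and is $(f(\Lambda_1)e,2e)$-regular.

The system $\cV'$ is obtained from $\cV$ by moves of the following kind. One deletes a direct summand of some $V_B$ and adds a system $\cE$ whose types are proper subsets of $B$, where the deleted summand maps into the sum of $\la\cE\ra_B^-$ and the image of $J_B$.
\end{lemma}

\begin{proof}
Put $\lambda_0=\Lambda$ and $\lambda_{j+1}=\lambda_j+f(\lambda_j)$. Suppose that after $j$ moves $\cJ+\cV$ has size $\leq\lambda_je$ and is not $(f(\lambda_j)e,2e)$-regular. Then a subspace of some $J_B\oplus V_B$ of dimension $>2e$ maps into some $\la\cE\ra_B^-$ with $|\cE|\leq f(\lambda_j)e$. If $\lambda_j\leq\Lambda'$, it meets $J_B$ in dimension $\leq e$, so its projection to $V_B$ has dimension $>e$. Delete this projection and add the part of $\cE$ with types $\subsetneq B$.

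List the numbers $\lfloor\dim V_B/e\rfloor$ in order of decreasing $|B|$. Each move decreases this vector lexicographically, and after $j$ moves its entries are at most $\lambda_j$. By K\"onig's lemma such sequences of vectors have length bounded by some $j_0=j_0(d,f,\Lambda)$. Take $\Lambda'=\lambda_{j_0}$.
\end{proof}

In the next two lemmas $m\leq n\leq2m+1-d$, the field $k$ is large, and $\kappa\in C^n(X_I)$ is a cocycle. Fix a total order $\prec$ on the nonempty proper subsets of $I$ which extends inclusion. The first lemma removes one type from the generators which vary with the simplex.

\begin{lemma}\label{stage}
Suppose that $\|\kappa(\sigma)\|_{\cJ+\cV(\sigma)}\leq e$ for all $\sigma$, where $\cJ$ and $\cV(\sigma)$ have size $\leq\Lambda e$ and all types of $\cV(\sigma)$ are $\preceq S$. Then there are a cochain $\beta'$, a system $\cJ'$, and systems $\cV'(\sigma)$ with types $\prec S$, such that for all $\sigma$
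\[
\|\beta'\|+|\cJ'|+|\cV'(\sigma)|\ll_\Lambda e,\qquad\|(\kappa-\delta\beta')(\sigma)\|_{\cJ'+\cV'(\sigma)}\ll e.
\]
\end{lemma}

\begin{proof}
Put $T=I\sm S$. Choose $a(\sigma)\in X_S\otimes X_T$ in the image of $V_S(\sigma)\otimes X_T$ so that $(\kappa-a)(\sigma)$ has partition rank $\leq e$ modulo $\cJ$ and the part of $\cV(\sigma)$ with types $\prec S$.

We first apply Lemma \ref{regular} to $\cJ$ alone, with a rapidly growing $f$. This only enlarges $\la\cJ\ra$. We may therefore assume that $|\cJ|\ll_\Lambda e$ and that $\cJ$ is so regular, in terms of its own size, that Lemma \ref{regular} applies to $\cJ$ and any $\cV$ of size $\leq(n+2)\Lambda e$, with an output to which Proposition \ref{division} applies. Here $e$ is multiplied by constants $\ll1$.

For $\tau\in K_{n+1}$ take $\cV$ to be the sum of the $\cV(\sigma)$ over the facets of $\tau$. Let $\cV^*$ be the output of Lemma \ref{regular}, and let $\cL(\tau)$ be its part with types $\prec S$. By the description of the moves, $V_S=V_S^*\oplus V''$, where $V''$ maps into
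\[
Y(\tau)=\la\cJ+\cL(\tau)\ra_S.
\]
Also, the part of $\cV$ with types $\prec S$ generates a subspace of $\la\cJ+\cL(\tau)\ra$. Write $\delta a(\tau)=\bar F+F''$ with $F\in V_S^*\otimes X_T$ and $F''\in Y(\tau)\otimes X_T$. Since $\delta a=-\delta(\kappa-a)$, we have $\|\bar F\|_{\cJ+\cL(\tau)}\leq(n+2)e$. Proposition \ref{division} for $\cJ+\cV^*$ gives $\bar F\in X_S\otimes Z(\tau)$, where
\[
Z(\tau)=\la\cJ+\cL(\tau)+\cE(\tau)\ra_T,\qquad|\cE(\tau)|\ll e.
\]

Apply Proposition \ref{matrix} with a finite set $\cS$, and put $\beta'=\beta-\kappa\circ h$. Since $\|\kappa\|\ll_\Lambda e$, we have $\|\beta'\|\ll_\Lambda e$. Since $\kappa$ is a cocycle, for $\sigma\in\cS$
\[
(\kappa-\delta\beta')(\sigma)=\bigl(a(\sigma')-\delta\beta(\sigma)\bigr)+(\kappa-a)(\sigma').
\]
Let $\cJ'$ be $\cJ$ together with $U_0$ and $W_0$. Let $\cV'(\sigma)$ consist of the $\cL(\tau)$ occurring in $Y_\sigma$ and $Z_\sigma$, and of the generators of types $\prec S$ attached to the simplices of $\sigma'$. What remains comes from $E_\sigma$, from $\ll1$ systems $\cE(\tau)$, and from $\ll1$ errors of rank $\leq e$. This proves the conclusion for $\sigma\in\cS$, with bounds independent of $\cS$.

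If we allow the full number of generators and of products for each admissible type, which costs a factor $2^d$, the conclusion becomes a countable system of polynomial equations. Since $k$ is compact, it holds for all $\sigma$ at once.
\end{proof}

The second lemma deals with the generators which do not vary.

\begin{lemma}\label{constants}
Let $\cD$ be a family of nonempty proper subsets of $I$, closed under taking nonempty subsets. Suppose that $\cJ$ has types in $\cD$, that $|\cJ|\leq\Lambda e$ and that $\|\kappa\|_\cJ\leq e$. Then there are a system $\cJ'$ with types in $\cD$ and a cocycle $\kappa_0$ with values in $\la\cJ'\ra$ such that $|\cJ'|\ll_\Lambda e$ and $\|\kappa-\kappa_0\|\ll e$.
\end{lemma}

\begin{proof}
We use induction on $d$ and then on $|\cD|$. If $\cD$ contains only singletons, let $\pi$ be the tensor product of projections of the $X_i$ whose kernels are the images of the $J_{\{i\}}$. Then $\kappa_0=\kappa-\pi\kappa$ works.

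Otherwise choose a maximal $S\in\cD$ with $|S|\geq2$, and put $T=I\sm S$. By Lemma \ref{regular} we may assume that $\cJ$ is sufficiently regular; its types stay in $\cD$. Choose cochains $F_B\in C^n(J_B\otimes X_{I\sm B})$ with $\|\kappa-\sum\bar F_B\|\leq e$. Then $\|\sum\delta\bar F_B\|\ll e$, so Proposition \ref{division} gives $\|\delta F_S\|_{\cJ|_T}\ll e$.

The space $J_S\otimes X_T$ has order $d'\leq d-1$, and $n+1\leq2m+1-d'$. Apply the present lemma to the cocycle $\delta F_S$, and then Proposition \ref{main-finite} to the remaining cocycle of rank $\ll e$. We get a cochain $\beta$ and systems $\cJ_1,\cJ_2$ for $J_S\otimes X_T$ such that $\delta(F_S-\beta)$ takes values in $\la\cJ_1+\cJ_2\ra$. Here $\|\beta\|+|\cJ_2|\ll e$ and $|\cJ_1|\ll_\Lambda e$, and the types of $\cJ_1$ are members of $\cD$ contained in $T$.

Let $\pi$ be a linear projection onto $\la\cJ_1+\cJ_2\ra$. Then $w=(1-\pi)(F_S-\beta)$ is a cocycle and $\|F_S-w\|_{\cJ_1}\ll e$. The cocycle $\bar w$ takes values in $\la\cJ\ra$. The cocycle $\kappa-\bar w$ has rank $\ll e$ modulo a system of size $\ll_\Lambda e$ with types in $\cD\sm\{S\}$, and we apply the induction hypothesis to it.
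\end{proof}

\begin{proof}[Proof of Proposition \ref{main-finite}]
Let $\|\kappa\|=r>0$, and put $e=r/\Lambda$. Each $\kappa(\sigma)$ lies in some $\la\cV(\sigma)\ra$ with $|\cV(\sigma)|\leq\Lambda e$. Suppose that $k$ is large. Apply Lemma \ref{stage} for all $S$ in decreasing order, and then Lemma \ref{constants}. We obtain
\[
\kappa=\delta\beta+\kappa_0+\kappa_1,\qquad\|\kappa_1\|\leq Ce,
\]
where $\kappa_0$ is a cocycle with values in some $\la\cJ\ra$, and $\|\beta\|+|\cJ|\ll_\Lambda e$. The constant $C$ does not depend on $\Lambda$. Fix $\Lambda\geq2C$, depending only on $d$ and $m$. Then $\kappa_1$ is a cocycle with $\|\kappa_1\|\leq r/2$, and we repeat the argument with $\kappa_1$. After finitely many steps the remainder vanishes, and the bounds form a geometric series.

This proves the proposition when $|k|$ is at least some $q_0(d,m)$. For a smaller field, apply it over an extension $k'$ of degree $\ll1$ with $|k'|\geq q_0$, and then apply a $k$-linear projection $k'\to k$ to all coefficients. Expanding the factors in a basis of $k'$ shows that ranks and sizes are multiplied by at most $[k':k]$.
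\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose first that only finitely many variables occur. If $M=N^d$ put $\tilde Q=Q$ for $Q\in M$. If $M=M^d$, let $\tilde Q$ be the symmetric $d$-linear form with $Q(x)=\tilde Q(x,\ldots,x)/d!$. In both cases a product of two forms contributes at most $2^d$ products to $\tilde Q$. Hence $\tilde Q$ has partition rank at most $2^d\rk(Q)$ over $\bar k$.

For finite $k$ we use two known results, in which the constants depend only on $d$. Over any finite field the partition rank and the analytic rank of a tensor agree up to a constant factor \cite[Theorem 1.1]{CY}. The analytic rank changes by at most a constant factor under any finite extension of finite fields \cite{MZ1}. Thus $\|\tilde Q\|\ll\rk(Q)$ for all the fields in the theorem. We apply Corollary \ref{cor} and, if $M=M^d$, restrict to the diagonal and divide by $d!$. This gives both assertions, with all factors and generators defined over $k$.

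In general, let $\hat R$ be the graded ring whose component of degree $j$ consists of all formal, possibly infinite, linear combinations of monomials of degree $j$. The case just treated applies after all but finitely many variables are set to zero. By compactness of $k$, both assertions hold with $\chi$, the factors and the generators taken in $\hat R$.

Since $k$ is perfect, a theorem of Erman, Sam and Snowden \cite{ESS} says that $\hat R$ is a polynomial ring on homogeneous generators. After a linear change of the generators of degree one, we may assume that our variables are among them. Sending all other generators to zero defines a graded retraction of $\hat R$ onto the ordinary polynomial ring. Applying it to $\chi$, the factors and the generators proves the theorem for $M^d$. For $N^d$ we then take the multilinear component of $\chi$, which multiplies ranks by at most $2^d$.
\end{proof}

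\section{Proof of Proposition \ref{matrix}}\label{sec-matrix}

All probability measures in this section have finite support. We use amenability in the following form. If $\Theta$ is a finite subset of an abelian group, there are nonempty finite sets $\Omega,\Omega'$ with $\Omega+\Theta\subset\Omega'$ and $|\Omega'|\leq2|\Omega|$. Then each translate of the uniform measure on $\Omega$ by an element of $\Theta$ is at most twice the uniform measure on $\Omega'$. When $G$ is finite one can use uniform measures on whole groups throughout.

Let $P_q$ be the disjoint union of $[q]$ and the set of nonempty subsets of $[q]$. A {\em flag} $\ff$ is a chain $S_0\subsetneq\dots\subsetneq S_q=[q]$ of nonempty subsets. For $\hat\sigma\in K(P_q)$, let $\hat\sigma_\ff\in K_q$ be its pullback under $i\mapsto S_i$. The first lemma converts bounds on average into uniform bounds.

\begin{lemma}\label{subdivision}
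For each finite $\cS\subset K_n$ there is a probability measure $\mu$ on $K_n$ with the following property. Given $\phi:K_n\to[0,\infty)$, one can extend every face $\sigma\in K_q$, $q\leq n$, of every member of $\cS$ to some $\hat\sigma\in K(P_q)$, compatibly with passing to faces, so that $\phi(\hat\sigma_\ff)\ll\mE_\mu\phi$ for all $\sigma\in\cS$ and all flags $\ff$.
\end{lemma}

\begin{proof}
Let $\lambda:P_q\to[q]$ be the identity on $[q]$ and send a subset to its maximum. We take $\hat\sigma=\lambda^*\sigma+\delta t_\sigma$, where $t_\sigma$ is a $G$-valued $(m-1)$-cochain supported on chains of $m$ subsets. We choose $t_\sigma$ by induction on $q$. Compatibility with faces prescribes it on the chains which do not contain the set $[q]$. Its remaining values form an element $t$ of a group $\Gamma_q$, which is a power of $G$.

Let $K_q^0$ be the kernel of the restriction $K_q\to K_{q-1}$, and let $s$ be a section of this restriction. For each flag,
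\[
\hat\sigma_\ff=s(\sigma^-_\ff)+\theta+p_\ff(t).
\]
Here $\sigma^-_\ff$ is the simplex already attached to the flag $S_0\subset\dots\subset S_{q-1}$ of a facet of $\sigma$. The element $\theta\in K_q^0$ is determined by $\sigma$, $\ff$ and the earlier choices, and $p_\ff:\Gamma_q\to K_q^0$ is a homomorphism. It is surjective, because an element of $K_q^0$ is the coboundary of its contraction with the vertex $0$, and this contraction vanishes on $[q-1]$.

Suppose that the choices in dimensions less than $q$ are made from finite sets independent of $\phi$. Then $\theta$ ranges over a finite set independent of $\phi$. Choose $\Omega_q,\Omega_q'\subset\Gamma_q$ as above for a finite set containing a lift of each $\theta$ under each $p_\ff$. Let $\nu_q$ be the average over $\ff$ of the images under $p_\ff$ of the uniform measure on $\Omega_q'$. For $t$ uniform in $\Omega_q$, the law of $\theta+p_\ff(t)$ is at most $2(q+1)!\,\nu_q$.

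Let $\mu$ be the law of $\sigma_n$, where $\sigma_0=0$, $\sigma_q=s(\sigma_{q-1})+\theta_q$, and the $\theta_q$ are independent with laws $\nu_q$. Put $\phi_n=\phi$ and $\phi_{q-1}(\sigma)=\mE\,\phi_q(s(\sigma)+\theta_q)$, so that $\phi_0=\mE_\mu\phi$. By averaging, for each $\sigma$ some $t\in\Omega_q$ satisfies
\[
\sum_\ff\phi_q(\hat\sigma_\ff)\leq2(q+1)!\sum_\ff\phi_{q-1}(\sigma^-_\ff).
\]
The lemma follows by induction on $q$.
\end{proof}

The next lemma is where the high connectivity of $K(G,m)$ enters. If $\Sigma$ is a cocycle on $P\times[b]$ and $J\subset[b]$, we write $\Sigma|J$ for its restriction to $P\times J$.

\begin{lemma}\label{section}
Let $P$ be a nonempty finite set and $1\leq b\leq m$. The restriction $K(P\times[b])\to K(P\times[b-1])$ has a set-theoretic section $s$ such that, for all $J\subset[b-1]$, the cocycle $s(\Sigma)|(J\cup\{b\})$ depends only on $\Sigma|J$.
\end{lemma}

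\begin{proof}
We choose an $(m-1)$-cochain $t$ with $\delta t=\Sigma$ such that $t|J$ depends only on $\Sigma|J$, by induction on $J$. Suppose that $t$ is defined on the union $\partial_J$ of the simplices on $P\times J'$, $J'\subsetneq J$. By the nerve theorem $\partial_J$ is empty or homotopy equivalent to a sphere of dimension $|J|-2<m-1$. So $H^{m-1}(\partial_J,G)=0$, and $t$ extends to a primitive of $\Sigma|J$. We fix one extension for each value of $\Sigma|J$. Finally, extend $t$ by zero to $P\times[b]$ and let $s(\Sigma)$ be its coboundary.
\end{proof}

Put $\ell=n-m+1$, so that $1\leq\ell\leq m$, and let $\tilde K_q=K([q]\times[\ell])$. Faces of elements of $\tilde K_q$ are taken in the first coordinate, and $\Sigma_P$ denotes the face of $\Sigma$ corresponding to $P\subset[q]$. Let $\pr^*:K_q\to\tilde K_q$ be the pullback under the projection. By Lemma \ref{section}, for $1\leq b\leq\ell$ and $\Sigma\in\tilde K_q$ we can write
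\begin{equation}\label{coord}
\Sigma|[b]=s(\Sigma')+\theta,\qquad\Sigma'=\Sigma|[b-1],\qquad\theta|[b-1]=0.
\end{equation}

\medskip
{\em A random simplex.} Take $\mu$ from Lemma \ref{subdivision}, and consider
\[
\mathbf\Sigma=\pr^*\sigma+\Xi\in\tilde K_n,\qquad\Xi=\Xi_1+\dots+\Xi_\ell.
\]
Here $\sigma,\Xi_1,\ldots,\Xi_\ell$ are independent, $\sigma$ has law $\mu$, and $\Xi_b$ is uniform on a finite subset $\Omega_b$ of the group $\{\Xi\in\tilde K_n:\Xi|[b-1]=0\}$. We can choose $\Omega_1,\ldots,\Omega_\ell$ successively so that the following holds.
\begin{itemize}
\item[$(\star)$] For all $b$ and all nonempty $P\subset[n]$, the law of the coordinates $(\Sigma',\theta)$ of $\mathbf\Sigma_P$ in \eqref{coord} is at most twice a product of two probability measures.
\end{itemize}
Indeed, $\Sigma'$ is a function of $\sigma,\Xi_1,\ldots,\Xi_{b-1}$. The coordinate $\theta$ is a function of the same variables, with finitely many values, plus the restriction of $\Xi_b$. Each of these values is the restriction of an element of the group containing $\Omega_b$: contract it with a vertex of $P\times[b-1]$, extend by zero, and take the coboundary. So amenability gives $(\star)$.

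\medskip
{\em Prisms.} Let $J\subset[\ell]$ have $b+1$ elements. For $\Sigma\in\tilde K_{n-b}$, the standard triangulation of the product of the simplices on $[n-b]$ and $J$ defines a chain in $\mZ K_n$ of length $\ll1$. Let $a_J(\Sigma)$ be the value of $a$ on this chain; it depends only on $\Sigma|J$. Define $(\delta a)_J$ in the same way. The formula for the boundary of a product gives, on $\tilde K_q$ with $q=n-b+1$ and $b\geq1$,
\begin{equation}\label{stokes}
(\delta a)_{[b]}=\delta(a_{[b]})+\sum_{j=0}^b(-1)^{q+j}a_{[b]\sm j}.
\end{equation}
For $\Sigma\in\tilde K_{m-1}$ let $W(\Sigma)$ be the smallest subspace of $X'$ with $a_{[\ell]}(\Sigma)\in X\otimes W(\Sigma)$. Its dimension is $\ll_\Lambda e$.

We shall define subspaces $E(\Sigma)\subset X'$ for $\Sigma\in\tilde K_q$, $m\leq q\leq n$, with $\mE\dim E(\mathbf\Sigma_P)\leq e$ for all $P$ with $|P|>m$. At the same time we prove by descending induction on $b=\ell,\ldots,0$ that there is a cochain $\beta_b$ on $\tilde K_{n-b-1}$, of matrix rank $\ll_\Lambda e$, such that for all $\Sigma\in\tilde K_{n-b}$
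\begin{equation}\label{descent}
(a_{[b]}-\delta\beta_b)(\Sigma)\in\Bigl(Y_b(\Sigma)+\sum_{j=0}^bU_{b,j}(\Sigma)\Bigr)\otimes X'+X\otimes Z_b(\Sigma),
\end{equation}
where
\begin{itemize}
\item $U_{b,j}(\Sigma)$ has dimension $\ll_\Lambda e$ and depends only on $\Sigma|([b]\sm j)$;
\item $Y_b(\Sigma)$ is a sum of $\ll_\Lambda1$ spaces $Y(\tau)$ and depends only on $\Sigma|[b]$;
\item $Z_b(\Sigma)$ is a sum of $\ll1$ spaces of the form $Z(\tau)$, $W(\Sigma_P)$ or $E(\Sigma_P)$.
\end{itemize}
For $b=\ell$ we take $Z_\ell=W$ and everything else zero.

\medskip
{\em The inductive step.} Assume \eqref{descent} for some $b\geq1$, and put $q=n-b+1$. Write $a_{[b]}-\delta\beta_b$ as a sum of cochains $\gamma_j$ with $\gamma_j(\Sigma)\in U_{b,j}(\Sigma)\otimes X'$ and a cochain with values in $Y_b\otimes X'+X\otimes Z_b$. Put $f_j=\delta\gamma_j+(-1)^{q+j}a_{[b]\sm j}$. Applying $\delta$ and using \eqref{stokes}, we get for $\Sigma\in\tilde K_q$
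\[
\sum_{j=0}^bf_j(\Sigma)\in Y'(\Sigma)\otimes X'+X\otimes Z'(\Sigma),
\]
where $Y',Z'$ have the same form as $Y_b,Z_b$. Moreover $f_j(\Sigma)\in U_j'(\Sigma)\otimes X'$, where $U_j'(\Sigma)$ has dimension $\ll_\Lambda e$ and depends only on $\Sigma|([b]\sm j)$. It follows that
\[
f_b(\Sigma)\in V(\Sigma)\otimes X'+X\otimes Z'(\Sigma),\qquad V=U_b'\cap\Bigl(Y'+\sum_{j<b}U_j'\Bigr).
\]

The space $V$ is a function of the coordinates $(\Sigma',\theta)$ in \eqref{coord}, and it lies in $U_b'$, which depends only on $\Sigma'$. Fix $P$ with $|P|=q+1$. Sample $\Sigma'$ and $\theta_1,\theta_2,\ldots$ independently from the two measures in $(\star)$. The expected increments of $\dim\sum_{i\leq N}V(\Sigma',\theta_i)$ are nonincreasing in $N$, and their sum is $\ll_\Lambda e$. So for some $N\ll_\Lambda1$ the next expected increment is at most $e/2$, and we can fix values of $\theta_1,\ldots,\theta_N$ for which this remains true.

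Pool these values over all $P$, and put $\Sigma^{(i)}=s(\Sigma')+\theta_i$. By $(\star)$, the dimension of $V(\Sigma)$ modulo $\sum_iV(\Sigma^{(i)})$ has expectation at most $e$ when $\Sigma=\mathbf\Sigma_P$, for each $P$. Hence there is a subspace $E(\Sigma)\subset X'$, of at most this dimension, with
\[
f_b(\Sigma)\in\sum_iV(\Sigma^{(i)})\otimes X'+X\otimes\bigl(Z'(\Sigma)+E(\Sigma)\bigr).
\]
Now $V\subset Y'+\sum_{j<b}U_j'$. So \eqref{descent} holds for $b-1$ with $\beta_{b-1}=\pm\gamma_b$, $Z_{b-1}=Z'+E$ and
\[
Y_{b-1}(\Sigma)=\sum_iY'(\Sigma^{(i)}),\qquad U_{b-1,j}(\Sigma)=\sum_iU_j'(\Sigma^{(i)}).
\]
By Lemma \ref{section}, the last space depends only on $\Sigma|([b-1]\sm j)$. This completes the induction. Note that $U_0:=U_{0,0}$ does not depend on $\Sigma$.

\medskip
{\em Conclusion.} Fix a value of $\Xi$ for which the function
\[
\phi(\sigma)=\sum_{|P|>m}\dim E\bigl((\pr^*\sigma+\Xi)_P\bigr)
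\]
satisfies $\mE_\mu\phi\ll e$, and apply Lemma \ref{subdivision} to $\phi$. For a face $\sigma\in K_q$ of a member of $\cS$ put
\[
\sigma'=\sum_\ff\pm\hat\sigma_\ff,\qquad\psi(\sigma)=\sum_\ff\pm\bigl(\pr^*\hat\sigma_\ff+\Xi_{[q]}\bigr)\in\mZ\tilde K_q,
\]
with the signs of the barycentric subdivision. The map $\psi$ commutes with $\partial$. Indeed, it is the image of the barycentric subdivision under the cocycle which is the sum of the pullback of $\hat\sigma$ under $(S,j)\mapsto S$ and the pullback of $\Xi$ under $(S,j)\mapsto(|S|-1,j)$, and this cocycle is compatible with faces. Since $\Xi|\{0\}=0$, we have $a_{\{0\}}(\psi(\sigma))=a(\sigma')$ for $\sigma\in\cS$.

Since $K_{m-1}=0$, every $(m-1)$-dimensional face of a simplex of $\psi(\sigma)$ is a face of $\Xi$. Let $W_0$ be the sum of the spaces $W$ attached to these faces of $\Xi$. Evaluating \eqref{descent} for $b=0$ on $\psi(\sigma)$ gives the required inclusion, with $\beta=\beta_0\circ\psi$. The bound $\dim E_\sigma\ll e$ is provided by Lemma \ref{subdivision}.

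Finally, the complex of ordered chains on $P_q$ is acyclic. So, by induction on $q$, the simplex $[q]$ and its barycentric subdivision are joined in it by a chain homotopy which is compatible with faces and depends only on $q$. Its image under $\hat\sigma$ gives $h$. On simplices which are not faces of members of $\cS$ we set $\beta$ and $h$ equal to zero. \qed

\section{Proof of Proposition \ref{division}}\label{sec-division}

We argue by induction on $d$, so Proposition \ref{division} and Corollary \ref{cor} are available for orders less than $d$. Throughout, $k$ is large. Subsystems of an $(N,e)$-regular system are $(N,e)$-regular, and we may always increase $e$ by a factor $\ll1$.

\begin{lemma}\label{intersection}
Let $F$ be a tensor of order less than $d$. Let $\cU_0,\ldots,\cU_{j+1}$ be systems whose types lie in a set of at most $j$ indices, where $j\leq d$. Suppose that their sum has size $\leq\Lambda e$ and is sufficiently regular. If $\|F\|_{\cU_0+\cU_\alpha}\leq e$ for $\alpha=1,\ldots,j+1$, then $\|F\|_{\cU_0}\ll e$.
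\end{lemma}

\begin{proof}
We use induction on $j$. For $j=0$ all the systems vanish. Otherwise fix a representation of $F$ modulo $\cU_0+\cU_1$. Let $S$ be a type of $\cU_1$, let $T$ be its complement, and let $F_S\in U_{1,S}\otimes X_T$ be the corresponding term. Subtract a representation modulo $\cU_0+\cU_\alpha$ and apply Proposition \ref{division}. This gives
\[
\|F_S\|_{(\cU_0+\cU_1+\cU_\alpha)|_T}\ll e,\qquad\alpha=2,\ldots,j+1.
\]
These systems involve at most $j-1$ indices, and the order of $F_S$ is at most that of $F$. By induction $\|F_S\|_{(\cU_0+\cU_1)|_T}\ll e$. Since $S\not\subset T$, the hypothesis of the lemma still holds when the type $S$ is deleted from $\cU_1$ and $e$ is multiplied by a constant. We delete all types of $\cU_1$ in turn.
\end{proof}

Fix $i\in I$. For $\xi\in X_i^*$ let $\cU(\xi)$ be the system whose component of type $B$, for $\emptyset\neq B\subsetneq I\sm i$, is $U_{B\cup i}$, mapped to $X_B$ by contraction with $\xi$. Its other components are zero.

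\begin{lemma}\label{slice}
Let $\cU$ be a sufficiently regular system of size $\leq\Lambda e$, and let $H\subset X_i^*$ have codimension $\leq\Lambda e$. Then for some $\xi_0\in H$ the system $\cU+\cU(\xi_0)$ is $(\Lambda e,Ce)$-regular, where $C\ll1$.
\end{lemma}

\begin{proof}
For $\xi\in H$ and a system $\cE$, consider the contraction map
\[
\varphi_{\xi,\cE}:\bigoplus_BU_{B\cup i}\longrightarrow\bigoplus_BX_B/\bigl(\operatorname{Im}U_B+\la\cE\ra_B^-\bigr),
\]
which is linear in $\xi$. Let $D_N(\xi)$ be the largest dimension of its kernel over all $\cE$ with $|\cE|\leq N$, and put $D_N=\min_{\xi\in H}D_N(\xi)$. This is nondecreasing in $N$ and at most $\Lambda e$. So there is $N$ with $\Lambda e\leq N\ll_\Lambda e$ such that $D_{N'}\leq D_N+e$, where $N'=(\Lambda+1)N$.

Choose $\xi_0$ with $D_{N'}(\xi_0)=D_{N'}$, and $\cE_0$ attaining $D_N(\xi_0)$. As $\cU$ is regular, it suffices to prove $D_N(\xi_0)\ll e$. Fix $B$, let $b=|B|$, and let $U\subset U_{B\cup i}$ be the corresponding component of the kernel of $\varphi_{\xi_0,\cE_0}$. We must show that $\dim U\ll e$.

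Let $\xi\in H$. Choose $\Lambda$ distinct elements $t\in k$, and for each of them a system attaining $D_N(\xi_0+t\xi)$. Let $\cE_\xi$ be the sum of these systems and $\cE_0$, so that $|\cE_\xi|\leq N'$. Consider the pencil $\varphi_0+t\varphi$, where $\varphi_0=\varphi_{\xi_0,\cE_\xi}$ and $\varphi=\varphi_{\xi,\cE_\xi}$. At each chosen $t$ its nullity is at least $D_N$. A nonzero minor of maximal size has degree at most $\Lambda e$, and it vanishes at each $t$ to order at least the drop in rank. So the nullity over $k(t)$ is at least $D_N-e$. On the other hand, the nullity of $\varphi_0$ is at most $D_N+e$.

By taking a Schur complement one sees that the rank of the pencil over $k(t)$ is at least the rank of $\varphi_0$ plus the rank of the map $\operatorname{Ker}\varphi_0\to\operatorname{Coker}\varphi_0$ induced by $\varphi$. So this map has rank at most $2e$. Thus the contraction $U(\xi)\subset X_B$ of $U$ satisfies
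\begin{equation}\label{pencil}
U(\xi)\subset W+W_\xi+\la\cE_\xi\ra_B^-,\qquad\dim W\leq\Lambda e,\quad\dim W_\xi\leq2e,
\end{equation}
where $W=\operatorname{Im}U_B+U_{B\cup i}(\xi_0)$ does not depend on $\xi$.

We now amplify, so that only $W_\xi$ matters. Let $w=\lceil\Lambda+N'/e\rceil$ and $\Theta=k^w$. Tensor the map $U\to H^*\otimes X_B$ with the identity of $\Theta^{\otimes(b+1)}$ to get
\[
\Phi:U\otimes\Theta^{\otimes(b+1)}\longrightarrow(H^*\otimes\Theta)\otimes\bigotimes_{j\in B}(X_j\otimes\Theta).
\]
We regard $\Phi$ as a tensor of order $b+2$. Contracting the factor $H^*\otimes\Theta$ with $(\xi_1,\ldots,\xi_w)\in H^w$ gives a map with image in $\sum_\alpha U(\xi_\alpha)\otimes\Theta^{\otimes b}$. By \eqref{pencil} this tensor of order $b+1<d$ has partition rank at most
\[
(\Lambda e+2ew)w^b+wN'w^{b-1}\leq3ew^{b+1}.
\]
By Corollary \ref{cor}(a), $\|\Phi\|\leq R$ for some $R\ll ew^{b+1}$. In each product of a decomposition of $\Phi$ choose the factor which does not involve the source of $\Phi$. At most $R$ of these factors involve all $b+1$ remaining indices, and the others form a system $\cF$ with $|\cF|\leq R$. So a subspace $L$ of codimension at most $R$ in the source is mapped into $\la\cF\ra_{B\cup i}^-$.

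Order the $w^{b+1}$ standard basis vectors $\theta$ of $\Theta^{\otimes(b+1)}$. Let $U_\theta$ be the set of $u\in U$ such that $L$ contains $u\otimes\theta$ plus terms involving only earlier basis vectors. The codimensions of the $U_\theta$ in $U$ add up to at most $R$, so one of them is $\ll e$. For this $\theta$, apply the corresponding coordinate functional in each copy of $\Theta$. We find that the image of $U_\theta$ in $H^*\otimes X_B$ lies in $\la\cF'\ra_{B\cup i}^-$ with $|\cF'|\leq R$.

Lift $\cF'$ from $H^*$ to $X_i$, and add the annihilator of $H$ as a component of type $\{i\}$. The resulting system $\cF''$ has size $\ll_\Lambda e$, and $U_\theta$ maps into $\la\cF''\ra_{B\cup i}^-$. Since $\cU$ is sufficiently regular, $\dim U_\theta\leq e$. Hence $\dim U\ll e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{division}]
Put $F=\sum_B\bar F_B$ and $T=I\sm S$. Given $i\in I$ and a decomposition of $F$ into at most $e$ products, let $H_i\subset X_i^*$ be the annihilator of the image of $U_{\{i\}}$ and of those factors in the decomposition which lie in $X_i$. If $d\geq3$, then for $\xi\in H_i$ we have $\bar F_{\{i\}}(\xi)=0$ and $\|F(\xi)\|\leq e$. We consider three cases in turn.

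\smallskip
{\em Case 1: $|S|=d-1\geq2$.} Let $T=\{i\}$ and $\xi\in H_i$. For $B\neq S,\{i\}$ the contraction $\bar F_B(\xi)\in X_S$ has partition rank at most $\dim U_B$. So $\|\bar F_S(\xi)\|\leq(\Lambda+1)e$. By Corollary \ref{cor}(a), all the $\bar F_S(\xi)$, $\xi\in H_i$, lie in some $\la\cE\ra_S^-$ with $|\cE|\ll_\Lambda e$. By regularity, the map $F_S:X_i^*\to U_S$ has rank at most $e$ on $H_i$. It therefore has rank at most $2e$ on the annihilator of the image of $U_{\{i\}}$. This means that $\|F_S\|_{\cU|_T}\leq2e$.

\smallskip
{\em Case 2: $2\leq|S|\leq d-2$.} Choose $i\in S$. By Case 1, $\bar F_{I\sm i}$ is within rank $2e$ of the image of $U_{\{i\}}\otimes X_{I\sm i}$. After changing $F_{\{i\}}$ and replacing $e$ by $3e$, we may thus assume that $F_{I\sm i}=0$ and $U_{I\sm i}=0$. This does not affect $F_S$ or $\cU|_T$.

Apply Lemma \ref{slice} $d$ times, each time with a sufficiently large value of its parameter $\Lambda$. The components added by the lemma do not involve $i$, so they do not affect later contractions. We obtain $\xi_1,\ldots,\xi_d\in H_i$ such that $\cU+\sum_\alpha\cU(\xi_\alpha)$ is sufficiently regular, with $e$ multiplied by a constant $\ll1$.

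Contracting the relation $\|\sum\bar F_B\|\leq e$ with $\xi_\alpha$ gives a relation of the same kind in $X_{I\sm i}$, for the system $\cU|_{I\sm i}+\cU(\xi_\alpha)$. In it $F_S$ is a direct component of the coefficient of type $S\sm i$. By induction on $d$,
\[
\|F_S\|_{\cU|_T+\cU(\xi_\alpha)|_T}\ll e,\qquad\alpha=1,\ldots,d.
\]
The tensor $F_S$ has order $|T|+1<d$, so Lemma \ref{intersection} with $j=|T|$ gives $\|F_S\|_{\cU|_T}\ll e$.

\smallskip
{\em Case 3: $S=\{i\}$.} If $i\notin B$, then $\bar F_B\in\la\cU|_T\ra$. If $i\in B$ and $|B|\geq2$, then $I\sm B\subset T$, and the previous cases give $\|\bar F_B\|_{\cU|_T}\ll e$. Hence $\|\bar F_S\|_{\cU|_T}\ll e$. By regularity the kernel of $U_S\to X_i$ has dimension at most $e$. So there is a linear map $X_i\to U_S$ which is a left inverse up to an error of rank at most $e$. Applying it to $\bar F_S$ gives $\|F_S\|_{\cU|_T}\ll e$.

For $d=2$ only Case 3 occurs, and it uses no induction hypothesis. This completes the proofs of Propositions \ref{division} and \ref{main-finite}, and of Theorem \ref{Main}.
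\end{proof}

\end{document}
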